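\documentclass[11pt]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathrm{L}}}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\divisor}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Relative direct summands}
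\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that splinters and derived splinters ascend along every regular map of noetherian rings, answering a question of Datta and Tucker. They also ascend along semistable maps. Under a finiteness hypothesis, splinters ascend along flat local maps whose closed fibre is a Gorenstein splinter. The main tool is a logarithmic differential on a family of curves. As a by-product, we obtain a proof of the direct summand theorem that uses neither perfectoid spaces nor almost mathematics.
\end{abstract}
\maketitle

A noetherian ring $R$ is a \emph{splinter} if every finite map $R \to S$ that is surjective on spectra splits as a map of $R$-modules. It is a \emph{derived splinter} if $R \to \RG(X,\calO_X)$ splits in $D(R)$ for every proper surjective map $X \to \Spec(R)$. Hochster conjectured that regular rings are splinters, and proved this for rings containing a field \cite{Hoc73}. Bhatt \cite{Bha14} treated covers of a smooth algebra over a $p$-adic discrete valuation ring that are ramified only along $p$ and the coordinate hyperplanes. Andr\'e \cite{And18} then proved the whole conjecture, and Bhatt \cite{Bha18} proved its derived variant.

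Datta and Tucker \cite{DT} proposed a relative strengthening: the splinter property should ascend along \emph{regular} maps, i.e., flat maps with geometrically regular fibres. They proved this for essentially \'etale maps. Lyu \cite{Lyu22a} proved it for rings containing a field, and for regular local maps whose closed fibre is a field. Diembeck \cite{Die26} recently proved the analogue in which one considers only proper birational maps. In mixed characteristic the question has, to our knowledge, remained open even for $R \to R[x]$.

We settle it here. Call an $R$-algebra $A$ \emph{semistable} if there is a faithfully flat \'etale map $A \to A_1 \times \dots \times A_m$ such that each $A_i$ is \'etale over a ring of the form
\[ R[x_1,\dots,x_n]/(x_1 \cdots x_r - a), \qquad 1 \leq r \leq n, \quad a \in R \text{ a nonzerodivisor}. \]
Smooth algebras are semistable, as one sees by taking $r = 1$.

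\begin{theorem}
\label{mainthm}
Let $R \to A$ be a map of noetherian rings which is regular or semistable. If $R$ is a splinter, then so is $A$. If $R$ is a derived splinter, then so is $A$.
\end{theorem}

There is no hypothesis on excellence, characteristic, residue fields or ramification. The theorem of \cite{Bha14} is contained in the case where $R$ is a discrete valuation ring and $A$ is smooth. The proof also shows that a finite cover of $A$ splits modulo any given positive integer after a finite extension of $R$, even if $R$ is not a splinter (Corollary \ref{finiteversion}). This allows us to treat singular fibres as well.

\begin{theorem}
\label{gorthm}
Let $(R,\fm,k) \to (A,\fn,\ell)$ be a flat local map of noetherian local rings of residue characteristic $p > 0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $A$ is essentially of finite type over $R$;
\item[(b)] $R$ and $A$ are excellent, and $\ell/k$ is separable.
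\end{enumerate}
If $R$ is a splinter and $A/\fm A$ is a Gorenstein splinter, then $A$ is a splinter.
\end{theorem}

This is a counterpart for splinters of Aberbach's ascent theorem for $F$-regular rings \cite{Abe01}. For regular $R$, it follows from work of Ma and Schwede \cite{MS21}. The Gorenstein hypothesis cannot be dropped, and neither can the assumption that (a) or (b) holds; see Remark \ref{sharp}.

The idea behind Theorem \ref{mainthm} is as follows. Given a cover $C \to \P^1$, choose points $Q_0$ and $Q_\infty$ above $0$ and $\infty$. As the Jacobian of $C$ is divisible, for any $N \geq 1$ there is a function $g$ with $\divisor(g) \equiv Q_0 - Q_\infty$ modulo $N$. The form $dg/g$ is integral on a semistable model of $C$ over an alteration of the base. Modulo $N$ its trace is $dx/x$, so by duality it splits the cover modulo $N$. The use of semistable curves and division in their Jacobians comes from Bhatt's work \cite{Bha15} on coherent cohomology. Producing differentials modulo $N$ in the form $dg/g$ is classical; compare Coleman \cite{Col84}. The strategy of splitting after a modification of the base is used in the birational setting in \cite{Lyu22b,Die26}.

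We collect the results that we quote in \S \ref{sec:review}. Theorem \ref{mainthm} is proved in \S \ref{sec:main}, and Theorem \ref{gorthm} in \S \ref{sec:gor}.

\section{Review of splinters and covers}
\label{sec:review}

All rings are noetherian. A \emph{proper cover} of a ring $A$ is a proper surjective map $X \to \Spec(A)$. A \emph{finite cover} of $A$ is a finite $A$-algebra whose spectrum is a proper cover. We write $\RG(X)$ for $\RG(X,\calO_X)$. The letter $\Lambda$ always stands for $\Q$ or for $\Z/N$ with $N \geq 1$, and $Y_\Lambda$ denotes $Y \times \Spec(\Lambda)$. We will use that a splinter is a finite product of normal domains, and that the splinter property descends along faithfully flat maps \cite[\S 2]{DT}.

\subsection{Obstruction classes}

Let $X$ be a proper cover of $A$. Define $F_X$ and $\ob(X)$ by the exact triangle
\[ F_X \xrightarrow{\ \ob(X)\ } A \longrightarrow \RG(X) \longrightarrow F_X[1]. \]
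A map $u:A \to M$ in $D(A)$ factors through $\RG(X)$ if and only if $u \circ \ob(X) = 0$. The complex $F_X$ is bounded with finitely generated cohomology. Hence $\Hom(F_X,A)$ is a finitely generated $A$-module. Moreover, if $M$ is bounded below and $A \to A'$ is flat, then
\begin{equation}
\label{basechange}
\Hom_{D(A)}(F_X,M) \otimes_A A' \simeq \Hom_{D(A')}(F_{X_{A'}}, M \otimes_A A').
\end{equation}
A map between two complexes that receive natural maps from $A$ will be called \emph{unital} if it is compatible with these maps.

\begin{lemma}
\label{divisibletorsion}
Let $X$ be a proper cover of $A$. If $A \to A \Lotimes_\Z \Lambda$ factors through $\RG(X)$ for every $\Lambda$, then $A \to \RG(X)$ splits.
\end{lemma}
\begin{proof}
Put $H = \Hom(F_X,A)$. Taking $\Lambda = \Q$ shows that $\ob(X)$ lies in the $\Z$-torsion submodule of $H$. This submodule is finitely generated over $A$, so some $N \geq 1$ kills it. Taking $\Lambda = \Z/N$ shows that $\ob(X) = Nh$ for some $h \in H$. Then $h$ is torsion too, and so $\ob(X) = 0$.
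\end{proof}

\subsection{Two theorems on covers}

A \emph{semistable curve} is a flat proper morphism whose geometric fibres are connected curves with at worst nodes. The first result is a form of de Jong's theorem \cite{dJ97} on families of curves.

\begin{theorem}[de Jong]
\label{dejong}
Let $R$ be a domain of finite type over $\Z$ with fraction field $K$, and let $\overline{X}$ be a projective $R$-scheme. Let $C$ be a smooth projective connected curve over $\overline{K}$, equipped with an $R$-morphism $C \to \overline{X}$ and distinct points $s_1,\dots,s_r \in C(\overline{K})$. Then there exist a normal integral proper cover $Y$ of $R$, with function field contained in $\overline{K}$, and a semistable curve $\calC \to Y$ with geometric generic fibre $C$, such that:
\begin{enumerate}
\item the $s_i$ extend to disjoint sections through the smooth locus of $\calC \to Y$;
\item the map $C \to \overline{X}$ extends to an $R$-morphism $\calC \to \overline{X}$.
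\end{enumerate}
\end{theorem}

This formulation is most quickly deduced from the theory of stable maps. After marking further points, the given data define a $\overline{K}$-point of a stack of pointed stable maps to $\overline{X}$. This stack is proper over $R$ with finite stabilisers \cite[Theorem 2.8]{AO01}, so it admits a finite surjection from a scheme \cite[Theorem 2.7]{EHKV01}. Lift the point to that scheme, and let $Y$ be the normalisation of its closure.

The second result is the degree zero part of \cite[Theorem 1.11]{Bha20}, where it is attributed to joint work of Bhatt and Lurie. We do not need it for the assertion about derived splinters.

\begin{theorem}[Bhatt--Lurie]
\label{bhattlurie}
Let $p$ be a prime, and let $Y \to \Spec(R)$ be a proper morphism of $p$-torsionfree noetherian schemes. There is a finite surjective map $Y' \to Y$ such that the pullback $H^0(Y,\calO/p) \to H^0(Y',\calO/p)$ lands in the image of $H^0(Y',\calO)$.
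\end{theorem}

\begin{corollary}
\label{liftfunctions}
Let $Y$ be an integral proper cover of a domain $R$. For each $\Lambda$, there are a finite extension of domains $R \subset R'$ and an $R$-algebra map $H^0(Y_\Lambda,\calO) \to R' \otimes_\Z \Lambda$.
\end{corollary}
\begin{proof}
If $\Lambda = \Q$, or if $R$ has positive characteristic, take $R' = H^0(Y,\calO)$. So assume that $R$ has characteristic $0$ and that $\Lambda = \Z/N$.

We claim that each $t \in H^0(Y,\calO/N)$ lifts to a global function on some integral scheme finite and surjective over $Y$. If $N > 1$, write $N = pN'$ with $p$ prime. By Theorem \ref{bhattlurie}, after passing to such a scheme, $t$ is congruent modulo $p$ to a global function $t_1$. Then $t - t_1 = pt'$ with $t' \in H^0(\calO/N')$, and the claim follows by induction on $N$.

Apply the claim successively to a finite set of generators of the $R$-module $H^0(Y,\calO/N)$. We obtain an integral $Y'$ such that, with $R' = H^0(Y',\calO)$, the pullback map lands in the subring $R'/N$ of $H^0(Y',\calO/N)$.
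\end{proof}

\section{Proof of Theorem \ref{mainthm}}
\label{sec:main}

We will establish the following property, which makes sense however singular the base may be.

\begin{definition}
A flat map $R \to A$ is \emph{relatively split} if, for every proper cover $X$ of $A$ and every $\Lambda$, there exist a proper cover $Y$ of $R$ and a unital map
\[ \RG(X) \longrightarrow A \otimes_R \RG(Y) \Lotimes_\Z \Lambda \]
in $D(A)$.
\end{definition}

We may always replace $Y$ by a proper cover of $R$ mapping to it. In particular, $Y$ can be taken integral when $R$ is a domain. Also, it suffices to check the property after base change to $R/\mathfrak{p}$ for each minimal prime $\mathfrak{p}$ of $R$, as we can take the disjoint union of the resulting covers.

\subsection{Conics}

\begin{proposition}
\label{conic}
If $a \in R$ is a nonzerodivisor, then $R \to A = R[x,y]/(xy-a)$ is relatively split.
\end{proposition}
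\begin{proof}
We may assume that $R$ is a domain and $a \neq 0$. Fix $X$ and $\Lambda$.

\smallskip
\emph{Step 1: compactification.} Let $W \subset \P^1_R \times_R \P^1_R$ be defined by $x_1y_1 = ax_0y_0$, where $x = x_1/x_0$ and $y = y_1/y_0$. This is a flat projective Gorenstein curve over $R$. The equations $y_0 = 0$ and $x_0 = 0$ cut out disjoint sections $\sigma_0$ and $\sigma_\infty$ through its smooth locus, and their complement is $\Spec(A)$. The function $x$ identifies the generic fibre of $W$ with $\P^1$, and the two sections with $0$ and $\infty$. Put $I = \calO_W(-\sigma_0-\sigma_\infty)$. The adjunction formula gives
\[ \omega_{W/R} \simeq \calO(-1,-1)|_W \simeq I. \]
Moreover $\RG(W) = R$, as $\calO(-1,-1)$ has no cohomology on $\P^1_R \times_R \P^1_R$. Both statements remain true after any base change.

We are free to replace $X$ by a proper cover of $A$ mapping to it. By Nagata compactification and Chow's lemma, we may therefore assume that $X$ is the preimage of $\Spec(A)$ under a surjective map $\overline{X} \to W$, with $\overline{X}$ projective over $R$.

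\smallskip
\emph{Step 2: a differential.} We construct the following data:
\begin{itemize}
\item an integral proper cover $Y$ of $R$, a semistable curve $\rho:\calC \to Y$, and an $R$-morphism $\calC \to \overline{X}$, which induces a $Y$-morphism $f:\calC \to W_Y$;
\item a sum $E = E_0 + E_\infty$ of pairwise disjoint sections of $\rho$ through the smooth locus, such that $f$ maps $E_0$ into $\sigma_0$ and $E_\infty$ into $\sigma_\infty$;
\item a section $\eta \in H^0(\calC_\Lambda, \omega_{\calC_\Lambda/Y_\Lambda}(E))$ whose residues along the sections in $E_0$ add up to $1$.
\end{itemize}
The element $a$ and the map $\overline{X} \to W$ descend to a subring $R_0 \subset R$ of finite type over $\Z$. Given data over $R_0$, with base $Y_0$, we get data over $R$ by pulling back to a reduced irreducible component of $Y_0 \otimes_{R_0} R$ that dominates $\Spec(R)$. So in this step we may assume that $R$ is of finite type over $\Z$.

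Let $K$ be the fraction field of $R$. Normalising a curve in $\overline{X}_{\overline{K}}$ that dominates $W_{\overline{K}}$, we find a smooth projective connected curve $C$ over $\overline{K}$ and a map $C \to \overline{X}$ such that the induced map $h:C \to W_{\overline{K}} = \P^1_{\overline{K}}$ is nonconstant. We claim that there exist $g \in \overline{K}(C)^\times$ and $\lambda \in \Lambda$ such that
\begin{equation}
\label{divisorcondition}
\lambda \cdot \divisor(g) \in \mathrm{Div}(C) \otimes \Lambda \ \text{ is supported on } h^{-1}\{0,\infty\}, \text{ and its part above $0$ has degree } 1.
\end{equation}
For $\Lambda = \Q$, take $g = h^*x$ and $\lambda = 1/\deg(h)$. For $\Lambda = \Z/N$, choose points $Q_0$ and $Q_\infty$ of $C$ above $0$ and $\infty$. Multiplication by $N$ is surjective on the $\overline{K}$-points of the Jacobian of $C$, in any characteristic. Hence there are a divisor $D$ and a function $g$ with
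\[ \divisor(g) = Q_0 - Q_\infty - ND, \]
and we take $\lambda = 1$.

Write $\divisor(g) = \sum n_i s_i$ with the $s_i$ distinct, and apply Theorem \ref{dejong} to obtain $\calC \to Y$. After normalising $Y$ in a finite extension of its function field, we may assume that $g$ is a rational function on $\calC$. Since $\rho$ is flat, a point of $\calC$ of codimension one either lies in the generic fibre, or is a generic point of the fibre above a point of $Y$ of codimension one. In both cases $\rho$ is smooth there. As $Y$ is normal and the fibres are Cohen--Macaulay, Serre's criterion shows that $\calC$ is normal.

The relative differential $dg/g$ is a rational section of the line bundle $\omega_{\calC/Y}(\sum s_i)$. We check that it is regular at every point of codimension one. This is clear on the generic fibre. Let $\zeta$ be a generic point of the fibre above a point $y \in Y$ of codimension one. By smoothness at $\zeta$, a uniformiser $t$ of $\calO_{Y,y}$ is also a uniformiser of $\calO_{\calC,\zeta}$. So $g = t^m u$ for a unit $u$ of $\calO_{\calC,\zeta}$, and $dg/g = du/u$ is regular at $\zeta$. By normality,
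\[ dg/g \in H^0\big(\calC, \omega_{\calC/Y}(\textstyle\sum s_i)\big). \]
Its residue along $s_i$ is the constant $n_i$, as can be checked at the generic point of $Y$.

Let $E_0$ and $E_\infty$ be the sums of those $s_i$ that generically lie above $0$ and $\infty$, respectively. They map into $\sigma_0$ and $\sigma_\infty$, because $Y$ is integral and $W$ is separated. Put $\eta = \lambda \cdot dg/g$ on $\calC_\Lambda$. By \eqref{divisorcondition}, its residue along any $s_i$ not contained in $E$ is zero. So $\eta$ is a section of $\omega_{\calC_\Lambda/Y_\Lambda}(E)$. Again by \eqref{divisorcondition}, its residues along $E_0$ add up to $1$.

\smallskip
\emph{Step 3: duality.} Base change to $B = Y_\Lambda$, keeping the notation $\calC$, $\rho$, $f$, $I$ and $E$. Let $\pi:W_B \to B$ be the projection. We claim that $\calO_{W_B} \to \R f_* \calO_\calC$ splits.

The map $f^*I \to \calO_\calC$ factors through $\calO_\calC(-E)$. Consider the composite
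\[ \tau:\R\pi_*(I \otimes \R f_* \calO_\calC) = \R\rho_* f^*I \longrightarrow \R\rho_* \calO_\calC(-E) \xrightarrow{\ \eta\ } \R\rho_* \omega_{\calC/B} \xrightarrow{\ \mathrm{tr}_\rho\ } \calO_B[-1]. \]
By Grothendieck duality for $\pi$, there is a map $\phi:I \otimes \R f_* \calO_\calC \to \omega_{W_B/B}$ with $\tau = \mathrm{tr}_\pi \circ \R\pi_*(\phi)$. Let $\phi_0:I \to \omega_{W_B/B}$ be the composite of $\phi$ with $I \to I \otimes \R f_*\calO_\calC$. If $\phi_0$ is an isomorphism, then $\phi_0^{-1} \circ \phi$, twisted by $I^{-1}$, is the desired retraction. By Step 1, $\phi_0$ is the product of an isomorphism and a function on $B$. To see that this function is a unit, it suffices to find a section $e$ of $\R^1\pi_* I$ whose image under $\tau$ is a unit.

Let $e$ be the boundary of $(1,0)$ for the sequence
\[ 0 \to I \to \calO_{W_B} \to \calO_{\sigma_0} \oplus \calO_{\sigma_\infty} \to 0. \]
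Its image in $\R^1\rho_* \calO_\calC(-E)$ is the boundary, for $0 \to \calO_\calC(-E) \to \calO_\calC \to \calO_E \to 0$, of the function equal to $1$ on $E_0$ and to $0$ on $E_\infty$. Multiplication by $\eta$ maps this last sequence to
\[ 0 \to \omega_{\calC/B} \to \omega_{\calC/B}(E) \to \omega_{\calC/B}(E)|_E \to 0. \]
The trace of the boundary of a section of $\omega_{\calC/B}(E)|_E$ is the sum of its residues, up to a universal sign. So $\tau$ sends $e$ to $\pm 1$, which proves the claim.

Now restrict the retraction to the open subscheme $U = \Spec(A) \times_R B$ of $W_B$. As $f^{-1}(U)$ maps to $X$ over $A$, we obtain unital maps
\[ \RG(X) \to \RG(f^{-1}(U)) \to \RG(U) = A \otimes_R \RG(Y_\Lambda). \]
It remains to give a unital map $\RG(Y_\Lambda) \to \RG(Y) \Lotimes_\Z \Lambda$. If $R$ has characteristic $0$, then $Y$ is flat over $\Z$ and the two sides agree. In positive characteristic, either $Y_\Lambda = Y$ and we use the natural map, or both sides vanish.
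\end{proof}

\subsection{From conics to regular maps}

The remaining steps are formal. Arguments similar to those for (1) and (4) below appear in \cite{Lyu22b} and \cite{Die26}.

\begin{lemma}
\label{permanence}
Relatively split maps have the following properties.
\begin{enumerate}
\item \'Etale maps are relatively split.
\item A composite of relatively split maps is relatively split.
\item Let $A$ be an $R$-algebra, and let $A \to A' = A_1 \times \dots \times A_m$ be faithfully flat. If each $R \to A_i$ is relatively split, then so is $R \to A$.
\item Let $A = \colim A_i$ be a filtered colimit of $R$-algebras, with $A$ noetherian. If each $R \to A_i$ is relatively split, then so is $R \to A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $R \to A$ be \'etale, and let $X$ be a proper cover of $A$. It is enough to find a proper cover $Y$ of $R$ such that $Y \otimes_R A \to \Spec(A)$ factors through $X$. We may assume that $R$ is a domain, and then, by approximation, that it is of finite type over $\Z$. Choose a finite extension $L$ of its fraction field such that $\Spec(A \otimes_R L)$ is a disjoint union of $L$-points, each of which lifts to $X$. Let $Y_1$ be the normalisation of $\Spec(R)$ in $L$. The connected components $U_j$ of $Y_1 \otimes_R A$ are integral, and are separated, \'etale and birational over $Y_1$. So they are open subschemes of $Y_1$. The closure of the chosen $L$-point in $X \times_A U_j$ is proper and birational over $U_j$. By Nagata compactification, it extends to a proper birational $Y_1$-scheme. Any proper birational $Y_1$-scheme dominating these finitely many schemes can serve as $Y$.

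(2) Suppose that $R \to A$ and $A \to A'$ are relatively split, and let $X$ be a proper cover of $A'$. Choose a proper cover $Y_1$ of $A$ that works for $X$, and then a proper cover $Y$ of $R$ that works for $Y_1$. We obtain unital maps
\[ \RG(X) \to A' \otimes_A \RG(Y_1) \Lotimes_\Z \Lambda \to A' \otimes_R \RG(Y) \Lotimes_\Z \Lambda \Lotimes_\Z \Lambda, \]
which we compose with the multiplication $\Lambda \Lotimes_\Z \Lambda \to \Lambda$.

(3) The map $R \to A$ is flat by descent. Given $X$, choose a proper cover of $R$ that works for each $X_{A_i}$, and let $Y$ be their fibre product. Put $M = A \otimes_R \RG(Y) \Lotimes_\Z \Lambda$. By \eqref{basechange}, the image of $\ob(X)$ in $\Hom(F_X,M)$ vanishes after tensoring with $A'$. Hence it vanishes.

(4) Again $R \to A$ is flat. Descend a given $X$ to a proper cover $X_i$ of some $A_i$, and put $X_j = X_i \otimes_{A_i} A_j$ for $j \geq i$. Using the \v{C}ech complexes of a finite affine open cover of $X_i$, we can represent $F_X$ as the colimit of complexes representing the $F_{X_j}$. Choose a bounded complex $G$ of finite free $A$-modules and a map of complexes $G \to F_X$ whose cone lies in $D^{\leq -2}$. For some $j$, this descends to a map $G_j \to F_{X_j}$ over $A_j$, with $G_j$ again bounded and finite free. Let $Y$ work for $X_j$, and put $M = A \otimes_R \RG(Y) \Lotimes_\Z \Lambda$. The composite
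\[ G_j \to F_{X_j} \to A_j \to A_j \otimes_R \RG(Y) \Lotimes_\Z \Lambda \]
is zero, and hence so is its base change $G \to F_X \to A \to M$. As $M$ lies in $D^{\geq -1}$, the map $\Hom(F_X,M) \to \Hom(G,M)$ is injective. So $F_X \to A \to M$ is zero.
\end{proof}

\begin{theorem}
\label{relsplit}
Regular maps and semistable maps of noetherian rings are relatively split.
\end{theorem}
\begin{proof}
Proposition \ref{conic} with $a = 1$ treats $R[x,x^{-1}]$. The map $R[x] \to R[x,x^{-1}] \times R[x,(x-1)^{-1}]$ is faithfully flat, so parts (3) and (2) of Lemma \ref{permanence} treat polynomial rings. Next, let $a \in R$ be a nonzerodivisor, and put $B_r = R[x_1,\dots,x_r]/(x_1 \cdots x_r - a)$. Then $B_1 = R$ and
\[ B_{r+1} \simeq B_r[x,y]/(xy - x_r). \]
The element $x_r$ is a nonzerodivisor in $B_r$, since it divides $a$ and $B_r$ is flat over $R$. So each $R \to B_r$ is relatively split, by Proposition \ref{conic} and part (2). Parts (1), (2) and (3) now treat all semistable algebras, including the smooth ones. Finally, a regular map is a filtered colimit of smooth maps by Popescu's theorem \cite[Tag 07GC]{SP}, so part (4) applies.
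\end{proof}

\begin{corollary}
\label{finiteversion}
Let $R$ be a domain, let $R \to A$ be regular or semistable, and let $S$ be a finite cover of $A$. For each $\Lambda$, there are a finite extension of domains $R \subset R'$ and an $A$-linear map $S \to A \otimes_R R' \otimes_\Z \Lambda$ sending $1$ to $1$.
\end{corollary}
\begin{proof}
Theorem \ref{relsplit} gives an integral proper cover $Y$ of $R$ and unital maps
\[ S \to A \otimes_R \RG(Y) \Lotimes_\Z \Lambda \to A \otimes_R \RG(Y_\Lambda). \]
Take $H^0$ and apply Corollary \ref{liftfunctions}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose first that $R$ is a derived splinter, and let $X$ be a proper cover of $A$. For each $\Lambda$, compose the map given by Theorem \ref{relsplit} with the map induced by a retraction $\RG(Y) \to R$. This gives a unital map $\RG(X) \to A \Lotimes_\Z \Lambda$. By Lemma \ref{divisibletorsion}, $A \to \RG(X)$ splits.

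Now suppose that $R$ is a splinter. We may assume that it is a domain. Let $S$ be a finite cover of $A$. For each $\Lambda$, Corollary \ref{finiteversion} and a retraction $R' \to R$ give a unital map $S \to A \otimes_\Z \Lambda$. If $R$ has characteristic $p > 0$, the case $\Lambda = \Z/p$ is the required splitting. Otherwise $A$ is flat over $\Z$, and we conclude by Lemma \ref{divisibletorsion}.
\end{proof}

\begin{remark}
The derived half of Theorem \ref{mainthm} uses neither Theorem \ref{bhattlurie} nor any case of the direct summand theorem, so it reproves the latter. Indeed, fields are derived splinters. So is $\Z$: by the valuative criterion, each of its proper covers receives a map from $\Spec(\calO_L)$ for some number field $L$, and $\Z \to \calO_L$ splits. An equicharacteristic regular ring is regular over its prime field, and an unramified regular local ring of mixed characteristic is regular over $\Z$. All these rings are therefore derived splinters. Hochster showed that the direct summand conjecture reduces to these cases \cite[Theorem 6.1]{Hoc83}. The resulting proof of Andr\'e's theorem involves no $p$-adic Hodge theory, and no perfectoid or almost mathematics.
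\end{remark}

\section{Proof of Theorem \ref{gorthm}}
\label{sec:gor}

Let $R \to A$ be as in Theorem \ref{gorthm}. Put $\overline{A} = A/\fm A$ and $d = \dim(\overline{A})$. Choose $z_1,\dots,z_d \in A$ lifting a system of parameters of $\overline{A}$, and choose $v \in A$ lifting a generator of the socle of $\overline{A}/(z_1,\dots,z_d)$. The fact that $\overline{A}$ is a splinter enters only through the following congruence.

\begin{lemma}
\label{congruence}
There are a power $q$ of $p$ and an element $c \in A$ such that
\[ c v^q \equiv (z_1 \cdots z_d)^{q-1} \pmod{(z_1^q,\dots,z_d^q) + \fm A}. \]
\end{lemma}
\begin{proof}
The ring $\overline{A}$ is an excellent local splinter of characteristic $p$. In an excellent local domain of characteristic $p$, the tight closure of a parameter ideal equals its plus closure \cite[Theorem 5.1]{Smi94}, so $\overline{A}$ is $F$-rational. Consequently the Frobenius $F$ is injective on $H = H^d_\fn(\overline{A})$, and $H$ has no $F$-stable submodules other than $0$ and $H$ \cite[Theorem 2.6]{Smi97}.

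The \v{C}ech class $\xi = [v/(z_1 \cdots z_d)]$ generates the socle of $H$, so it lies in every nonzero submodule. In particular $\xi \in \overline{A} \cdot F(\xi)$, and so the submodules $\overline{A} \cdot F^e(\xi)$ increase with $e$. Their union is nonzero and $F$-stable, hence equal to $H$. Thus $[1/(z_1 \cdots z_d)] = c \cdot F^e(\xi)$ for some $c$ and $e$. Put $q = p^e$. As $\overline{A}$ is Cohen--Macaulay, the map $\overline{A}/(z_1^q,\dots,z_d^q) \to H$ sending $b$ to $[b/(z_1 \cdots z_d)^q]$ is injective. The congruence follows.
\end{proof}

Hypotheses (a) and (b) serve to produce a Noether normalisation relative to $R$. Write $R[T] = R[T_1,\dots,T_d]$, and map it to $A$ by $T_i \mapsto z_i$.

\begin{lemma}
\label{normalisation}
There exist a flat local map $A \to A'$, with $\fn A'$ the maximal ideal of $A'$, and a factorisation $R[T] \to P \to A'$ such that:
\begin{enumerate}
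\item $R[T] \to P$ is regular, and $P$ is local with maximal ideal $\fm_P = (\fm,T)P$;
\item $P \to A'$ is finite and flat.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), lift a transcendence basis of $\ell/k$ to $A$. This gives a map $R[T,t_1,\dots,t_r] \to A$, under which $\fn$ contracts to the prime generated by $\fm$ and the $T_i$. The ring $A$ is a local ring of a finite type $R[T,t]$-algebra at a point where that algebra is quasi-finite. Let $P$ be the henselisation of $R[T,t]$ at the above prime, and let $A'$ be the henselisation of $A$. Then (1) holds, and $A'$ is finite over $P$.

In case (b), let $A'$ be the completion of $A$. Choose a flat local map from $R$ to a complete local ring $R_\ell$ with $R_\ell/\fm R_\ell = \ell$. As $\ell/k$ is separable, $R_\ell$ is formally smooth over $R$. So there is a local $R$-algebra map $R_\ell \to A'$ inducing the identity on $\ell$. Put $P = R_\ell[[T]]$. Then $A'$ is finite over $P$, because $A'/(\fm,z_1,\dots,z_d)$ has finite length. The map $R[T]_{(\fm,T)} \to P$ is flat with closed fibre $\ell$, hence formally smooth. A formally smooth local map with excellent source is regular \cite{And74}, so (1) holds.

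In both cases $P/\fm P$ is regular of dimension $d$, and $A'/\fm A'$ is a finite Cohen--Macaulay local algebra of dimension $d$ over it. This algebra is therefore flat. Since $A'$ is flat over $R$, the fibrewise criterion shows that $A'$ is flat over $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gorthm}]
By faithfully flat descent, it suffices to show that $A'$ is a splinter. The congruence of Lemma \ref{congruence} persists in $A'$, and $A'/\fm_P A'$ is Gorenstein with socle generated by $v$. These facts and Lemma \ref{normalisation} are all that we use, so we write $A$ and $\fn$ for $A'$ and its maximal ideal. As $A$ is finite free over $P$ with Gorenstein closed fibre, $\Hom_P(A,P)$ is a free $A$-module of rank one. Let $\Phi$ be a generator.

Let $S$ be a finite cover of $A$. We claim that for each $N = p^n$ with $n \geq 1$, there is a $P$-linear map
\begin{equation}
\label{functional}
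\varphi:S \to P/N \quad \text{with} \quad \varphi(v) = 1.
\end{equation}
Grant this for the moment. By adjunction, $\varphi$ corresponds to an $A$-linear map
\[ S \to \Hom_P(A,P/N) = (A/N) \cdot \Phi. \]
If this map sends $1$ to $u\Phi$, then $\Phi(uv) = 1$ in $P/N$. Since $\fn v \subset \fm_P A$, the element $u$ must be a unit. Rescaling gives a unital map $S \to A/N$. If $p = 0$ in the domain $R$, this is a splitting. Otherwise $A$ is flat over $\Z$. The class $\ob(\Spec(S))$ is then divisible by every power of $p$ in a finitely generated $A$-module, so it vanishes by Krull's intersection theorem.

It remains to prove \eqref{functional}. By Lemma \ref{congruence}, we can write
\[ cv^q = (z_1 \cdots z_d)^{q-1} + \sum_i b_i z_i^q + \sum_j m_j a_j \]
with $b_i, a_j \in A$ and $m_j \in \fm$. Choose a finite extension of domains $R \subset R_1$ containing elements $\mu_j$ and $\varpi$ with $\mu_j^q = m_j$ and $\varpi^q = p$. Put
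\[ P_1 = P \otimes_{R[T]} R_1[w_1,\dots,w_d], \qquad \text{where } T_i \mapsto w_i^q. \]
The map $R_1[w] \to P_1$ is a finite base change of a regular map. So $R_1 \to P_1$ is regular.

Adjoin $q$-th roots $\gamma$, $\beta_i$ and $\alpha_j$ of $c$, $b_i$ and $a_j$ to $S \otimes_P P_1$. The result is a finite cover of $P_1$, in which the element
\[ \delta = \gamma v - (w_1 \cdots w_d)^{q-1} - \sum_i z_i \beta_i - \sum_j \mu_j \alpha_j \]
satisfies $\delta^q = ps$ for some $s$. Adjoin one more element $\theta$, subject to $\theta^q = s$ and $\varpi\theta = \delta$, and call the resulting ring $S_1$. These two equations have a solution at every geometric point: take $\theta = \delta/\varpi$ where $\varpi \neq 0$, and any $q$-th root of $s$ where $\varpi = 0$. Thus $S_1$ is still a finite cover of $P_1$. It is an $S$-algebra, and in it we have
\begin{equation}
\label{rootequation}
\gamma v = (w_1 \cdots w_d)^{q-1} + \sum_i z_i \beta_i + \sum_j \mu_j \alpha_j + \varpi\theta.
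\end{equation}

Corollary \ref{finiteversion}, applied to $R_1 \to P_1$, gives a finite extension of domains $R_1 \subset R'$ and a $P_1$-linear map
\[ \psi:S_1 \to P_1 \otimes_{R_1} R'/N \]
with $\psi(1) = 1$. The target is a free module over $D = P \otimes_R R'/N$, with basis the monomials in the $w_i$ having all exponents less than $q$. Let $\kappa$ be the $D$-linear functional giving the coefficient of $(w_1 \cdots w_d)^{q-1}$. By \eqref{rootequation},
\[ \epsilon := \kappa(\psi(\gamma v)) \in 1 + (T_i,\mu_j,\varpi)D. \]
The ring $D$ is finite over $P$, and each of $T_i$, $\mu_j$ and $\varpi$ has a power in $\fm_P D$. These elements therefore lie in the Jacobson radical of $D$, and $\epsilon$ is a unit. Finally, $R$ is a splinter, so there is an $R$-linear retraction $R' \to R$. It induces a $P$-linear map $r:D \to P/N$ with $r(1) = 1$. The map
\[ \varphi(b) = r\big(\epsilon^{-1} \kappa(\psi(\gamma b))\big), \qquad b \in S, \]
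satisfies \eqref{functional}.
\end{proof}

\begin{remark}
\label{sharp}
Theorem \ref{gorthm} fails without the Gorenstein hypothesis, even in case (a). Singh \cite{Sin99} constructed a graded algebra over a field $k$, with a homogeneous nonzerodivisor $t$, which is not $F$-pure although its quotient by $t$ is $F$-regular. Its localisation at the homogeneous maximal ideal is flat over $k[t]_{(t)}$ with closed fibre a splinter, but is not itself a splinter. The theorem also fails if neither (a) nor (b) is assumed, since Datta and Tucker \cite{DT} exhibit a non-excellent local splinter of positive characteristic whose completion is not a splinter.
\end{remark}

\begin{remark}
Two questions are left open. We do not know whether the separability assumption in case (b) of Theorem \ref{gorthm} can be removed; it is used only in Lemma \ref{normalisation}. Nor do we know whether a smooth algebra over a non-noetherian splinter is a splinter. This is true over valuation rings \cite{AD21}, but our passage from splittings modulo $N$ to a true splitting relies on the finite generation of $\Hom(F_X,A)$.
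\end{remark}

\end{document}
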